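\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Wave operators for the Zakharov system\\ at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the wave operators for the Zakharov system in space dimension 3 on the critical space $L^2\oplus\dot H^{-1/2}\oplus\dot H^{-3/2}$. The asymptotic states may be arbitrarily large, and they need not have finite energy, additional decay or any symmetry. At low frequency the wave data may even come within a logarithm of the energy class. The solution is unique among all those which converge in norm to the given free solution, and the wave operators are local analytic diffeomorphisms. They cannot be smooth at any lower Sobolev regularity.
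\end{abstract}

\noindent AMS Classification: Primary 35P25. Secondary 35B40, 35Q55.

\noindent Key words: Wave operators, Zakharov system, critical regularity.

\section{Introduction}

The subject of this paper is the Cauchy problem at infinite initial time for the Zakharov system (Z)$_3$,
\begin{equation}\label{Z}
i\partial_tu=-\tfrac12\Delta u+Au,\qquad (\partial_t^2-\Delta)A=\Delta|u|^2
\end{equation}
in $\R^{3+1}$. This system models Langmuir waves \cite{Zak}. The complex function $u$ is the envelope of the electric field and the real function $A$ is the fluctuation of the ion density. With $\omega=(-\Delta)^{1/2}$ and $N=A+i\omega^{-1}\partial_tA$, it becomes
\begin{equation}\label{Z1}
i\partial_tu=-\tfrac12\Delta u+(\operatorname{Re}N)u,\qquad i\partial_tN=\omega N+\omega|u|^2 .
\end{equation}
The energy space for $z=(u,N)$ is $H^1\oplus L^2$. At finite times the Cauchy problem can be solved well below that level. It is locally well posed in $H^s\oplus H^\ell$ for $\ell>-1/2$, $2s>\ell+1/2$ and $\ell\le s\le\ell+1$ \cite{BH}; see also \cite{GTV,San}. The excluded corner $(s,\ell)=(0,-1/2)$ is the critical one. Indeed $L^2\oplus\dot H^{-1/2}$ is invariant under the dilations $(u,N)\mapsto(\lambda^{3/2}u,\lambda^2N)(\lambda^2t,\lambda x)$, which change nothing in \eqref{Z1} except the coefficient of $\omega N$.

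The published scattering theory for (Z)$_3$ requires much more of the data. Wave operators were first constructed by Ozawa and Tsutsumi \cite{OT}, and then for general large data by Shimomura \cite{Shi}. Ginibre and Velo \cite{GV} reduced the assumptions to $u_+\in H^2\cap W^2_1$ and $N_+\in H^1$, with further derivatives of the wave data in $L^1$. In the energy space, radial solutions are treated in \cite{GN,GNW} and small solutions with angular regularity in \cite{GLNW}. Small, smooth and localized solutions are treated in \cite{HPS}. The result closest to ours is that of Spitz \cite{Spi}. He randomizes an arbitrary asymptotic state of finite energy and obtains almost surely a solution, which is unique in a time weighted class. In dimension 4 and higher, where the dispersion is stronger, scattering is known in Sobolev spaces of critical regularity \cite{BGHN,KTs,CHN}. In dimension 3, scattering in a translation invariant space is listed as open in \cite{CN}, even for small data.

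Here we construct the wave operators for (Z)$_3$ at the critical regularity itself, for data of any size. The construction has two steps.

\medskip\noindent\underline{Step 1}. We estimate, globally in time, the form $\iint Vu\bar v\,dx\,dt$, where $V$ is close to a solution of the free wave equation and $u,v$ are close to solutions of the free Schr\"odinger equation. Closeness is measured by the 2-variation of the free data, as in \cite{KoT,HHK}. At high frequency the wave is almost static on the Schr\"odinger time scale, and Schr\"odinger waves can return to it many times. We therefore measure the variation of $V$ in time, but that of $u$ and $v$ along a space coordinate adapted to their direction of propagation. The use of a space coordinate as evolution variable is borrowed from \cite{IK,BIKT}. The three factors then jump across three different families of hyperplanes. The main input is that the product of two free waves generates a third one which decays like $|t|^{-1}$ in $L^\infty$, although the first two are only in $L^2$.

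\medskip\noindent\underline{Step 2}. We solve the integral equation at infinite initial time by contraction. The asymptotic dynamics is the free one, with no correction term. Large data are allowed because the terms containing the asymptotic state become small in operator norm at late times.

\medskip
We now fix some notation. We write $\|\cdot\|_r$ for the norm in $L^r$, in space or in space time according to the argument, and $L^qL^r$ for $L^q_tL^r_x$. The spectrum of a function is the support of its Fourier transform in $x$. The free groups are
\[
U(t)=e^{it\Delta/2},\qquad W(t)=e^{-it\omega},\qquad S(t)=U(t)\oplus W(t).
\]
We define $\cH^{s,\ell}$ by the norm
\begin{equation}\label{H}
\|z\|_{\cH^{s,\ell}}^2=\|u\|_{H^s}^2+\|q_\ell(\omega)N\|_2^2,\qquad q_\ell(r)=\la r\ra^\ell\log^5(2+1/r),
\end{equation}
and we set $\cH=\cH^{0,-1/2}$. Thus
\[
L^2\oplus\dot H^{-1/2}\subset\cH\subset L^2\oplus H^{-1/2}.
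\]
A classical solution of \eqref{Z1} on an interval $J$ is called smooth if all its space derivatives lie in $C(J,\cH)$. By a \emph{solution} we mean a function in $C(J,\cH)$ which, near each point of $J$, is a uniform limit in $\cH$ of smooth solutions. We shall see that these are the solutions given locally by the integral equation.

Our main result is the following.

\begin{proposition}\label{P1}
Let $z_+\in\cH$.

(1) There exist $T<\infty$ and a solution $z$ of \eqref{Z1} on $[T,\infty)$ such that
\begin{equation}\label{conv}
\|z(t)-S(t)z_+\|_{\cH}\to0\qquad\text{as }t\to\infty .
\end{equation}
Any two solutions satisfying \eqref{conv} coincide wherever both are defined.

(2) The same $T$ can be used for all asymptotic states near $z_+$. The wave operator $\Omega_T:z_+\mapsto z(T)$ is a real analytic diffeomorphism from a neighbourhood of $z_+$ onto a neighbourhood of $z(T)$ in $\cH$. For small $z_+$ one can take $T=0$.
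\end{proposition}

In particular the range of the wave operator is open in $\cH$, and it contains all small Cauchy data. The next statement covers higher regularities, among them those of the energy space and of \cite{GV}.

\begin{proposition}\label{P2}
Assume either that
\begin{equation}\label{range}
\ell\ge-1/2,\qquad 2s\ge\ell+1/2,\qquad \ell<s<\ell+1,
\end{equation}
or that $s=\ell+1>1/2$. If $z_+\in\cH^{s,\ell}$, then the solution of Proposition \ref{P1} is continuous in $\cH^{s,\ell}$ for large $t$, and \eqref{conv} holds in that space.
\end{proposition}

Finally, the exponents of $\cH$ cannot be lowered without losing the smoothness of the wave operator.

\begin{proposition}\label{P3}
Let $(s,\ell)\in\R^2$. Suppose that the quadratic term of $\Omega_0$ at the origin, restricted to data with Fourier transforms in $C_c^\infty(\R^3\setminus0)$, is bounded in $\cH^{s,\ell}$. Then $\ell\ge-1/2$ and $2s\ge\ell+1/2$, so that $\cH^{s,\ell}\subset\cH$.
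\end{proposition}

\begin{remark}
The logarithm in \eqref{H} acts only on the low frequencies of $N$. The condition it imposes holds if their contribution lies in $\dot H^{-\sigma}$ for some $\sigma>0$, or in $L^p$ for some $p<2$. We have not been able to remove it, so that we do not reach all of $L^2\oplus H^{-1/2}$. It follows from the assumptions of Proposition 1.2 of \cite{GV}, but not from those of Proposition 1.1 of that paper. Unlike \cite{GV}, we assume no decay of the data and obtain no rate in \eqref{conv}.
\end{remark}

\section{Estimates for the free equations}

In this section the speed of sound is a parameter: $W(t)=e^{-ict\omega}$ with $0<c\le1$. We fix $0<\mu\le8$ and set $P=\psi(\omega/\mu)$, where $\psi$ is real, smooth, supported in $[1/4,4]$ and equal to 1 on $[1/2,2]$. Implicit constants do not depend on $c$, on $\mu$ or on the scale $R>0$ introduced below. We use the Strichartz inequalities \cite{KT}
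\begin{equation}\label{str}
\|U(t)f\|_{L^qL^r}\ls\|f\|_2,\qquad 2/q+3/r=3/2,\quad 2\le q\le\infty .
\end{equation}
We study the form
\[
\Lambda(V,u,v)=\iint Vu\bar v\,dx\,dt .
\]
Throughout this section the wave factor $V$ has spectrum in $\mu/4\le|\eta|\le4\mu$. No such condition is imposed on the Schr\"odinger factors $u$ and $v$.

The \emph{profiles} of the factors are $W(-t)V$, $U(-t)u$ and $U(-t)v$. A factor is \emph{free} if its profile is constant, and its norm is then the $L^2$ norm of the profile. A factor $w$ is a \emph{packet} if its profile $f$ lies in $H^1(\R,L^2)$, and we then set
\[
[w]_R^2=R^{-1}\|f\|_{L^2L^2}^2+R\,\|\partial_tf\|_{L^2L^2}^2 .
\]
Let $Z\in L^2(\R,L^2)$, and let $\widetilde Z$ be its Fourier transform in $t$. Suppose that
\begin{equation}\label{crit}
\int_{|\tau|\le M}\|\widetilde Z(\tau)\|_2^2\,d\tau\ls b^2M\qquad\text{for all }M>0 .
\end{equation}
The Schwarz inequality with the weight $\la R\tau\ra$ then gives $|\int\la Z,f\ra\,dt|\ls b\,[w]_R$.

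The first lemma is a convolution estimate of the type studied in \cite{BH}. In the form needed here it has an elementary proof.

\begin{lemma}\label{L1}
Let one factor be a packet $w$, and let the other two be free, of norm at most 1. Let $\xi_0\ge0$ be such that one of the free Schr\"odinger factors has spectrum in $|\xi|\ge\xi_0$. Then
\[
|\Lambda(V,u,v)|\ls b\,[w]_R,\qquad b=(\mu+c+\xi_0)^{-1/2}.
\]
\end{lemma}

\begin{proof}
We write $\Lambda$, or its conjugate, as $\int\la Z,f\ra\,dt$ and check \eqref{crit}.

Suppose first that $w$ is the wave factor, and let $u=Uf_1$, $v=Uf_2$. The frequencies $\xi$ of $u$ and $\xi+r\theta$ of $v$, with $\theta\in S^2$, produce the time frequency $r(\xi\cdot\theta+r/2-c)$. Hence, up to the sign of $\tau$,
\[
\|\widetilde Z(\tau)\|_2^2\ls\int_{S^2}\int_{\mu/4}^{4\mu}\Big(\int_{\theta^\perp}|\hat f_1(p_-\theta+\zeta)|\,|\hat f_2(p_+\theta+\zeta)|\,d\zeta\Big)^2dr\,d\theta ,
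\]
where $p_\pm=c+\tau/r\pm r/2$. Cut $\theta^\perp$ into four quadrants and apply the Schwarz inequality in each. This produces two variables $\zeta,\zeta'$ with $\zeta\cdot\zeta'\ge0$. Set
\[
\xi=p_-\theta+\zeta,\qquad \xi'=p_+\theta+\zeta',\qquad m=(\xi+\xi')/2,\qquad k=\xi'-\xi .
\]
Since $dr\,d\tau=r\,dp_-dp_+$, we obtain for any $\beta\ge0$
\begin{equation}\label{cs}
\int\beta\,\|\widetilde Z\|_2^2\,d\tau\ls\iint|\hat f_1(\xi)|^2|\hat f_2(\xi')|^2\int_\Sigma r\,\beta\big(r(m\cdot\theta-c)\big)\,d\theta\,d\xi\,d\xi' .
\end{equation}
Here $r=k\cdot\theta$, and $\Sigma$ is the set of $\theta$ such that $\mu/4\le r\le4\mu$ and $|k_\perp|\le2|m_\perp|$, where $\perp$ denotes the projection on $\theta^\perp$. If $\Sigma$ is not empty, then $|\xi|+|\xi'|\ls|m|+\mu$.

Let $\beta$ be the indicator of $[-M,M]$ with $M\ge\mu^2/64$. The inner integral in \eqref{cs} vanishes unless $c\ls|m|+M/\mu$. It is bounded by $C\mu\min(1,M/(\mu|m|))$, and hence by $Cb^2M$.

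For the remaining values of $M$ we prove that
\begin{equation}\label{stat}
\|\widetilde Z(\tau)\|_2\ls b\qquad\text{for }|\tau|\le\mu^2/64 .
\end{equation}
Let $G(\theta)=m\cdot\theta-c-\tau/r$. If $G$ has a zero in $\Sigma$, then $c\le|m|+\mu$. By the coarea formula it suffices to show that $\int_\Sigma\delta(G)\,d\theta\ls(|m|+\mu)^{-1}$. The gradient of $G$ on the sphere is $m_\perp+\tau r^{-2}k_\perp$, and on $\Sigma$ the second term has length at most $|m_\perp|/2$.

If $|m|\ge\mu/16$, we use polar coordinates $(\vartheta,\varphi)$ with axis $m$. Then $|\partial_\vartheta G|\ge\frac12|m|\sin\vartheta$ on $\Sigma$. Since $rG$ is a trigonometric polynomial of degree 2, there are at most four zeros in $\Sigma$ on each meridian. This gives the bound $C/|m|$.

If $|m|<\mu/16$, take two zeros $\theta,\theta'\in\Sigma$, at which $|m_\perp|$ has the values $\rho\ge\rho'$. From $r^2=|k|^2-|k_\perp|^2$ we get $|r-r'|\le8\rho^2/\mu$. Hence $|m\cdot\theta-m\cdot\theta'|\le2\rho^2/\mu$, and $\rho^2-\rho'^2\le\rho^2/4$. Thus $|m_\perp|\sim\rho$ on the whole zero set, and that set lies in a cap of radius $C\rho/\mu$ about $k/|k|$. It is part of an algebraic curve of degree 4, so that its length is $O(\rho/\mu)$ by Crofton's formula. This gives the bound $C/\mu$ and proves \eqref{stat}.

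Suppose now that $w$ is a Schr\"odinger factor, say $v$. The bound \eqref{stat} is an estimate of $\Lambda(e^{\pm it\tau}V,u,v)$ for three free factors, so that it also holds for the new $Z$. It remains to show that $\|Vu\|_2\ls\mu b$, and likewise with $\bar V$. If $\mu\gtrsim c+\xi_0$, this follows from $\|V\|_{L^\infty L^3}\|u\|_{L^2L^6}\ls\mu^{1/2}$. Otherwise every frequency $p$ of the product satisfies $|p|+c\gtrsim b^{-2}\gg\mu$, and
\[
\|Vu\|_2^2\ls\sup_{p,E}\int_{|\eta|\sim\mu}\delta\big(\tfrac12|p-\eta|^2\pm c|\eta|-E\big)\,d\eta\ls\mu^2b^2 .
\]
For the last bound, integrate first in the angle if $|p|\ge c/2$, and in $|\eta|$ if $|p|<c/2$.
\end{proof}

We next show that the wave generated by a product decays like $|t|^{-1}$. We begin with the Schr\"odinger equation.

\begin{lemma}\label{L2}
Let one of $V,u$ be free, of norm at most 1. Let the other be a packet $w$ which vanishes for $|t-t_0|<D$. Then
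\[
\Big\|\int U(t_0-t)(Vu)\,dt\Big\|_\infty\ls(\mu D)^{-1}[w]_R .
\]
The same holds with $\bar V$ in place of $V$.
\end{lemma}

\begin{proof}
By translation we may take $t_0=0$ and evaluate at $x=0$. We treat $t>0$. The case $t<0$ is the same, and passing to $\bar V$ only changes the sign of $c$. If the profiles at time $t$ are $g$ and $f$, then
\[
[U(-t)(Vu)](0)=(2\pi)^{-3/2}\int e^{it(|\eta|^2/2-c|\eta|)}\hat g(\eta)f(t\eta)\,d\eta .
\]
For $t\ge D$ only the restriction of $f$ to $|x|\ge\mu D/4$ matters. Let $H_t(g,f)$ be the right hand side with $f$ so restricted, and put $H_t=0$ for $t\le0$. Then $H_t=0$ for $t<D/16$, and $\|H_t\|\ls t^{-3/2}$. Hence $\int\|H_t\|^2dt\ls D^{-2}$. Moreover, with $\eta=r\theta$ and $\rho=tr$,
\[
\int e^{it\tau}H_t\,dt=C\int_{S^2}\int_{\mu D/4}^\infty e^{-ic\rho}f(\rho\theta)\int e^{i\rho(r/2+\tau/r)}\hat g(r\theta)\,r\,dr\,d\rho\,d\theta .
\]
For $|\tau|\le\mu^2/64$, the derivative of $r/2+\tau/r$ is at least $1/4$. By the Plancherel theorem in $\rho$, the integral is then $O((\mu D)^{-1}\|f\|_2\|g\|_2)$. Thus \eqref{crit} holds with $b=(\mu D)^{-1}$, whichever of $f$ and $g$ depends on time.
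\end{proof}

For the wave equation we need an estimate on spherical shells. We use the following inequality of Krasikov \cite{Kra}, which is elementary for $\nu=1/2$:
\begin{equation}\label{kra}
|x^2-\nu^2+\tfrac14|^{1/4}\,|J_\nu(x)|\le(2/\pi)^{1/2}\qquad(\nu\ge1/2,\ x>0).
\end{equation}
We fix $\zeta\in C_c^\infty((1/2,2))$, equal to 1 near 1.

\begin{lemma}\label{L3}
Let $\phi\in\mathcal S(\R)$ have Fourier support in $[1/8,16]$. For $M\ge1$ and $|\tau|\le2^{-8}$,
\[
\Big|\iint e^{it\tau}\phi(|x|-M)\,\zeta(|x|/M)\,U(t)f\,\overline{U(t)h}\,dx\,dt\Big|\le C_\phi\|f\|_2\|h\|_2 ,
\]
where $C_\phi$ is a Schwartz seminorm of $\phi$.
\end{lemma}

\begin{proof}
Expand $f$ and $h$ in spherical harmonics and apply the Hankel transform, with the energy $E$ as spectral variable. The time integral fixes the difference of the two energies. It therefore suffices to bound
\[
Q=\int\phi(\rho-M)\zeta(\rho/M)\,y_1y_2\,d\rho,\qquad y_j=\rho^{1/2}J_{l+1/2}(\sqrt{2E_j}\,\rho),
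\]
uniformly in $l\ge0$ and $E_j>0$ with $|E_1-E_2|=|\tau|$. We have $y_j''+q_jy_j=0$ with $q_j=2E_j-l(l+1)\rho^{-2}$. By \eqref{kra} and $|J_\nu|\le1$, we also have $y_j^2\le\min(\rho,|q_j|^{-1/2})$.

Put $\gamma=q_1'(M)=q_2'(M)$ and $a_j=|q_j(M)|+\gamma$, and assume that $a_1\le a_2$. On $[M/2,2M]$ we have $\gamma/8\le q_j'\le8\gamma$. Thus the integral of $|q_j|^{-1/2}$ over a subinterval of length at most 1 is $O(\gamma^{-1/2})$. Also $|q_j|\ge|q_j(M)|/2$ as long as $16\gamma|\rho-M|\le|q_j(M)|$. It follows that
\begin{equation}\label{yj}
\int_{M/2}^{2M}\la\rho-M\ra^{-3}y_j^2\,d\rho\ls a_j^{-1/2}.
\end{equation}
In particular $|Q|\ls a_1^{-1/2}$, which suffices if $a_1\ge1$.

For $a_1\le1$, let $p=y_1y_2$ and $d=q_1-q_2$, so that $|d|\le2^{-7}$. The two differential equations give
\[
(\partial^2-d)^2p=-4(q_1p)''+2(q_1'p)' .
\]
By the support condition, $\phi=(\partial^2-d)^2\phi_1$ with $\phi_1$ bounded in $\mathcal S$. Integrate by parts. The terms produced by commuting $(\partial^2-d)^2$ with $\zeta(\rho/M)$ are $O(1)$, because $|p|\le2M$ and $\phi_1$ decays rapidly. The other terms are bounded by
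\[
C\int_{M/2}^{2M}\la\rho-M\ra^{-4}(|q_1|+q_1')\,|p|\,d\rho .
\]
Since $|q_1|+q_1'\ls a_1\la\rho-M\ra$, this is $O(a_1^{1/2})$ by \eqref{yj}.
\end{proof}

\begin{lemma}\label{L4}
Let one of $u,v$ be free, of norm at most 1. Let the other be a packet $w$ with time support in an interval $I$ of length $R/100$, and assume that $D=\operatorname{dist}(t_0,I)\ge R/4$. Then
\[
\Big\|\int W(t_0-t)P^2(\bar uv)\,dt\Big\|_\infty\ls\frac1{\mu cD}\Big(1+\frac R{cD}\Big)[w]_R .
\]
\end{lemma}

\begin{proof}
By translation and time reversal, we have to estimate $\Lambda(W(t)\varphi,u,v)$, where $\varphi$ is the kernel of $P^2$ and $I\subset[D,2D]$. Let $M=\mu cD$. If $M\le1$, Lemma \ref{L1} suffices, so we assume that $M\ge1$. There is a fixed $\phi\in\mathcal S$ with Fourier support in $[1/4,4]$ such that, for $t\in I$,
\begin{align*}
W(t)\varphi&=\frac{\mu^2}{|x|}\Big[\phi\big(\mu(|x|-ct)\big)-\phi\big(-\mu(|x|+ct)\big)\Big]\\
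&=\frac{\mu^2}{ct}\,\phi\big(\mu(|x|-ct)\big)\,\zeta\Big(\frac{|x|}{ct}\Big)+O\Big(\frac{\mu}{(cD)^2}\Big).
\end{align*}
Since $\|u\bar v\|_1\le R[w]_R$, the error term is acceptable.

In the main term we use the pseudoconformal identity
\[
U(t)f(x)=(it)^{-3/2}e^{i|x|^2/2t}\,\big(U(-1/t)\hat f\big)(x/t)
\]
and the variables $y=\mu Dx/t$, $s=-\mu^2D^2/t$ and $\beta=D/t\in[1/2,1]$. That term becomes
\[
\frac1{cD}\iint\beta^{-1}\phi\Big(\frac{|y|-M}{\beta}\Big)\zeta\Big(\frac{|y|}M\Big)\,U(s)f_1\,\overline{U(s)f_2}\,dy\,ds ,
\]
where $f_1,f_2$ are the images of the two profiles under a fixed unitary map. Multiply $\beta^{-1}\phi(\rho/\beta)$ by a cut-off in $\beta$ supported in $[1/4,2]$, and expand it as $\sum_\nu e^{i\nu\beta}\phi_\nu(\rho)$. The $\phi_\nu$ satisfy the assumption of Lemma \ref{L3} and decrease rapidly in $\mathcal S$.

Let $f(s)$ be the time dependent profile, multiplied by $e^{\pm i\nu\beta}$. Then
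\[
\|\widetilde f\|_{L^1L^2}+\|\partial_sf\|_{L^1L^2}\ls\la\nu\ra[w]_R .
\]
Split $f$ smoothly at time frequency $2^{-8}$. The low frequency part is estimated by Lemma \ref{L3} and the first norm. The high frequency part is bounded in $L^1L^2$ by the second norm, and is estimated by the Schwarz inequality in $y$.
\end{proof}

We end with an orthogonality property. For each $R$ we fix a smooth partition of unity $(\chi_I)$ in time, made of translates of one function. The supports $I$ have length $R/100$ and bounded overlap, and $\sum_I[\chi_Iw]_R^2\ls[w]_R^2$. Let $\Pi$ be a convolution in $x$ whose kernel has $L^1$ norm $O(1)$. We call
\[
\cT(V,u)=\Pi\int U(-t)(Vu)\,dt
\]
the \emph{output} of $V$ and $u$. We use the same notation when $V$ is replaced by $\bar V$, which is the case when the output is paired with the first Schr\"odinger factor of $\Lambda$.

\begin{lemma}\label{L5}
For finitely many $I$, let $\cT_I$ be the output of a packet $w_I$ supported in $I$ and of a free factor of norm at most 1. Assume that the packets are all of the same type, that the free factors take at most $n$ distinct values, and that $\sum[w_I]_R^2\le E$. Then
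\begin{equation}\label{R1}
\Big\|\sum\cT_I\Big\|_2^2\ls\mu^{-1}\log(2n)\,E .
\end{equation}
If $n=1$ and $\sum\|\cT_I\|_2^2\le\eps^2E$, then
\begin{equation}\label{R2}
\Big\|\sum\cT_I\Big\|_2^2\ls\mu^{-1}\eps^{2/3}E .
\end{equation}
\end{lemma}

\begin{proof}
Let $M\ge1$. The pairs $I,I'$ at distance at most $MR$ contribute $O(M\sum\|\cT_I\|_2^2)$ to the square of the norm. Now fix $I$ and $M'=2^jM$ with $j\ge0$, and consider the $I'$ at distance between $M'R$ and $2M'R$ from $I$. They form $O(\min(n,M'))$ groups, each with a common free factor. The product which defines $\cT_I$ has $L^1$ norm at most $R[w_I]_R$. Applying Lemma \ref{L2} to each group, we get
\[
\Big|\Big\la\cT_I,\sum_{I'}\cT_{I'}\Big\ra\Big|\ls\frac{\min(n,M')^{1/2}}{\mu M'}\,[w_I]_R\Big(\sum_{I'}[w_{I'}]_R^2\Big)^{1/2}.
\]
Summation over $I$ and $j$ yields
\[
\Big\|\sum\cT_I\Big\|_2^2\ls M\sum\|\cT_I\|_2^2+\mu^{-1}E\sum_{j\ge0}\min\big(1,n/(2^jM)\big)^{1/2}.
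\]
For \eqref{R1}, take $M=1$ and use Lemma \ref{L1}. For \eqref{R2}, we may then assume that $\eps\le1$, and we take $M=\eps^{-4/3}$.
\end{proof}

\section{The trilinear estimate}

This section carries out Step 1. We first define the function spaces, with $c=1$.

Let $V^2$ be the space of right continuous functions $f:\R\to L^2$ with finite norm
\[
\|f\|_{V^2}=\sup_a\|f(a)\|_2+\sup_{a_0<\dots<a_n}\Big(\sum_j\|f(a_{j+1})-f(a_j)\|_2^2\Big)^{1/2}.
\]
If $\|f\|_{V^2}\le1$, then $f$ is a uniformly convergent sum
\begin{equation}\label{levels}
f=\sum_{j\ge0}f_j,\qquad f_j\text{ a step function with }O(4^j)\text{ steps and values of norm }O(2^{-j}).
\end{equation}
This is seen by stopping $f$ each time it has moved by $2^{-j}$; see \cite{KoT,HHK}. For $\mu\in2^{\mathbb Z}$, let $Y_\mu$ be the space of functions $W(t)g(t)$ with $g\in V^2$ and spectrum in $\mu/2\le|\eta|\le2\mu$.

The Schr\"odinger frequencies are labelled by an index $\alpha$. Each index has a size $\lambda_\alpha$, a region $\Xi_\alpha$ and a \emph{clock} $\sigma_\alpha(t,x)$. There is one low index, with
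\[
\lambda_\alpha=1,\qquad\Xi_\alpha=\{|\xi|\le2\},\qquad\sigma_\alpha=t .
\]
The others are the pairs $\alpha=(\lambda,e)$, with $\lambda\ge2$ dyadic and $e\in\{\pm e_1,\pm e_2,\pm e_3\}$. For them
\[
\lambda_\alpha=\lambda,\qquad\Xi_\alpha=\{\lambda/2\le|\xi|\le2\lambda,\ \xi\cdot e\ge|\xi|/2\},\qquad\sigma_\alpha=x\cdot e .
\]
Let $(P_\alpha)$ be a smooth partition of unity subordinate to the $\Xi_\alpha$. Let $\Pi_\alpha$ be smooth multipliers equal to 1 on $\Xi_\alpha$ and supported in $|\xi|\le4\lambda_\alpha$, and also in $\xi\cdot e\ge\lambda/8$ if $\alpha=(\lambda,e)$. All the symbols are real, and are dilates of finitely many functions.

We define $X_\alpha$ as the space of functions
\begin{equation}\label{X}
u(t,x)=\big[U(t)f(\sigma_\alpha(t,x))\big](x)+r(t,x).
\end{equation}
Here $f\in V^2$ has spectrum in $\Xi_\alpha$, and the \emph{remainder} $r$ has spectrum in $|\xi|\le4\lambda_\alpha$. The norm is the infimum of
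\[
\|f\|_{V^2}+\|(\lambda_\alpha^2+|\tau|)^{1/2}\widetilde r\,\|_2 .
\]
These spaces are translation invariant. If $f$ is a step function and $r=0$, we call $u$ a step function. It then coincides with a free solution on each of finitely many \emph{slabs}, which are bounded by level sets of the clock. The same terms apply to $Y_\mu$, with the clock $t$.

A triple $(\mu,\alpha_1,\alpha_2)$ is \emph{compatible} if $\mu/2\le|\xi-\xi'|\le2\mu$ for some $\xi\in\Xi_{\alpha_1}$ and $\xi'\in\Xi_{\alpha_2}$. We then write $\lambda_i=\lambda_{\alpha_i}$ and
\[
\lambda=\max(\lambda_1,\lambda_2),\qquad\kappa=\min(\lambda_1,\lambda_2)/\lambda,\qquad\Theta=2\lambda/\min(\mu,\lambda_1,\lambda_2).
\]
Two of the three frequencies are comparable to $\lambda$, and the third is comparable to $\lambda/\Theta$.

\begin{proposition}\label{T}
Let $(\mu,\alpha_1,\alpha_2)$ be compatible and let $J$ be a bounded interval. Let $V,u,v$ have norms at most 1 in $Y_\mu,X_{\alpha_1},X_{\alpha_2}$.

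(1) We have $|\Lambda(1_JV,u,v)|\ls\lambda^{-1/2}\kappa^{1/2}\log^4\Theta$.

(2) If a Schr\"odinger factor of frequency $\lambda$ has no remainder, then $\kappa^{1/2}$ can be replaced by $\kappa$.

(3) Fix the triple, and let $V=W(t)g$ with $g\in\mathcal S$. Then $\Lambda(1_JV,u,v)\to0$ as $\inf J\to\infty$, uniformly in $u,v$ without remainders.
\end{proposition}

The three factors lie in $L^3(J\times\R^3)$, and the expansions \eqref{levels} converge in that space. The form is therefore well defined.

For the rest of the section we rescale $x$ by $\lambda$ and $t$ by $\lambda^2$, preserving the $L^2$ norms. This extracts the factor $\lambda^{-1/2}$ and puts us in the setting of Section 2, with $c=1/\lambda\le\kappa$. We again write $\mu$ for the rescaled wave frequency. The Schr\"odinger frequencies become $\kappa_i=\lambda_i/\lambda$. We write $\sigma_0=t,\sigma_1,\sigma_2$ for the three clocks and $\Pi_1,\Pi_2$ for the two multipliers. If $\sigma_i=t$ for $i=1$ or 2, then $c=\kappa_i\ge1/\Theta$. Below, $C$ and $\delta$ denote positive absolute constants.

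\begin{lemma}\label{LS}
Let $V,u,v$ be step functions with $n_0,n_1,n_2$ steps and with values of norm at most 1. Assume that $V$ has bounded time support, and let $n=n_0n_1n_2$. Then, for $0<\eps\le1$,
\begin{align}
|\Lambda(V,u,v)|&\ls\kappa\,n^{1/2}\log(n\Theta),\label{S0}\\
|\Lambda(V,u,v)|&\ls\Theta^Cn_0^{-\delta}\,n^{1/2}\log(n\Theta),\label{S1}\\
|\Lambda(V,u,v)|&\ls\Theta^Cn_0\big(\eps^{-C}+\eps^{1/4}(n_1n_2)^{1/2}\log(n\Theta)\big).\label{S2}
\end{align}
If $V=1_JW(t)g$ with $g\in\mathcal S$, the term $\eps^{-C}$ can be omitted when $\inf J$ is large enough, depending on $g$, $\eps$ and the triple.
\end{lemma}

\begin{proof}
Let $S_a$ and $S_b'$ be the slabs of $u$ and $v$. On them we write $u=u_a=U\Pi_1f_a$ and $v=v_b=U\Pi_2h_b$. A \emph{cell} is the intersection of three slabs, one for each factor.

\medskip\noindent\emph{(a) Elementary bounds.} Since $|v|^2\le\sum|v_b|^2$, the Strichartz norms of $v$ are $O(n_2^{1/2})$. Together with the Bernstein inequality, this gives the first two of the estimates
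\begin{equation}\label{elem}
\|Vv\|_2\ls(\kappa_2n_2)^{1/2},\qquad\||V|^{3/4}v\|_2\ls n_2^{1/2},\qquad\|V^2v\|_2\ls(\Theta n_0)^{1/2}.
\end{equation}
For the third we use the $L^4$ Strichartz inequality for the wave equation. Combined with the Sobolev inequality in $t$, it gives $\|V\|_{L^4_xL^\infty_t}^4\ls n_0$. If $\sigma_2\ne t$, then $v$ is a single free solution at each $x$, so that $\|v\|_{L^\infty_xL^2_t}\ls1$. If $\sigma_2=t$, we use instead $\|V\|_4^4\ls n_0/c$ and $\|v\|_\infty\ls1$. This proves \eqref{elem}, and the H\"older inequality then gives
\begin{equation}\label{elem2}
\|Vv\|_2\ls\Theta\,n_0^{1/10}n_2^{2/5}.
\end{equation}
The same estimates hold for $u$. We also recall the local smoothing inequality, which follows from the Plancherel theorem: the $L^2$ norm of $U(t)\Pi_if$ on a level set of $\sigma_i$ is $O(\kappa_i^{-1/2}\|f\|_2)$.

\medskip\noindent\emph{(b) Proof of \eqref{S0} for small $\kappa$.} Let, for instance, $\kappa_1=\kappa$ and $\kappa_2=1$. Write $x=(y,x')$ with $y=\sigma_2$. The velocity of $v_b$ in the direction $y$ is at least $1/4$, whereas that of a free piece $w$ of $V$ or $u$ is $O(\kappa)$. By the Plancherel theorem and a change of variables in the two frequencies dual to $y$,
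\[
\iint\|w\|_{L^2_{x'}}^2\|v_b\|_{L^2_{x'}}^2\,dy\,dt\ls1
\]
(compare \cite{PV}). Using the Bernstein inequality in $x'$ and summing over the steps, we get
\[
\|uv\|_2\ls\kappa(n_1n_2)^{1/2},\qquad\|Vv\|_{L^2_{t,y}L^1_{x'}}\ls(n_0n_2)^{1/2}.
\]
Split $V=V^{lo}+V^{hi}$ and $u=u^{lo}+u^{hi}$ smoothly, at time frequencies between $1/40$ and $1/20$. Since $\sigma_2$ does not involve $t$, the time frequencies of $v$ satisfy $|\tau|\ge1/8$. Therefore
\begin{equation}\label{nonres}
|\Lambda(V,u,v)|\le\|V^{hi}\|_2\|u^{lo}v\|_2+\|u^{hi}\|_{L^2_{t,y}L^\infty_{x'}}\|Vv\|_{L^2_{t,y}L^1_{x'}} .
\end{equation}
The free pieces of $V$ and $u$ have small time frequencies. Smoothing the jumps at unit scale therefore shows that $\|V^{hi}\|_2\ls n_0^{1/2}$, and that $\|u^{hi}\|_2\ls n_1^{1/2}$ if $\sigma_1=t$. If $\sigma_1\neq t$, then $u^{hi}=0$. Finally $u^{lo}$ is an average of time translates of $u$. Both terms in \eqref{nonres} are thus $O(\kappa n^{1/2})$.

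\medskip\noindent\emph{(c) Decomposition into layers.} Let $d_i$ be the distance from $\sigma_i$ to the set of jumps of the $i$-th factor, and let $d=\min d_i$. For dyadic $R$ choose smooth functions $\zeta_{i,R}$ of $\sigma_i$, with values in $[0,1]$, equal to 0 for $d_i\le R$ and to 1 for $d_i\ge2R$, and with $j$-th derivatives $O(R^{-j})$. Put $\rho_R=\zeta_{0,R}\zeta_{1,R}\zeta_{2,R}$. On the support of $V$ we have the finite decomposition
\[
1=(1-\rho_1)+\sum_{R\ge1}(\rho_R-\rho_{2R}),\qquad\rho_R-\rho_{2R}=m_R^0+m_R^1+m_R^2 .
\]
Here $m_R^i$ is the term of the telescoping sum which contains $\zeta_{i,R}-\zeta_{i,2R}$. It is supported where $d\ge R$ and $d_i\le4R$. Its product with the indicator of any cell is therefore smooth at scale $R$.

The term $1-\rho_1$ is supported in the union of the sets $E_i=\{d_i\le2\}$. By local smoothing, $\|1_{E_1}u\|_2\ls(n_1/\kappa)^{1/2}$. Using \eqref{elem} on $E_1$ and $E_2$, and the $L^{8/3}L^4$ estimate on $E_0$, we get
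\begin{equation}\label{low1}
\iint_{d\le2}|Vuv|\ls\kappa^{-1/2}n_0^{1/4}(n_1n_2)^{1/2}.
\end{equation}
If $n_0\le3$, we also have $\|1_{E_0}u\|_2\ls n_1^{1/2}$. Separating the regions $|V|\le\eps$ and $|V|>\eps$, we then deduce from \eqref{elem} that
\begin{equation}\label{low2}
\iint_{d\le2}|Vuv|\ls\Theta\big(\eps^{1/4}(n_1n_2)^{1/2}+\eps^{-3}\big).
\end{equation}
The term $\eps^{-3}$ is absent if $|V|\le\eps$ everywhere.

For $R\ge1$ we fix $V$ and regard $\Lambda((\rho_R-\rho_{2R})V,u,v)$ as a form in the sequences $(f_a)$ and $(h_b)$. Let $\cK_R$ be the corresponding operator on $\ell^2(L^2)$. The norm $[\cdot]_R^2$ of a Schr\"odinger packet is additive over disjoint supports. The part of the support of $m^1_R$ in a slab $S_a$ lies within $4R$ of its two faces. Hence local smoothing gives
\begin{equation}\label{pack}
[m_R^1u]_R^2\ls\kappa^{-1}\sum\|f_a\|_2^2,\qquad[m_R^2v]_R^2\ls\kappa^{-1}\sum\|h_b\|_2^2 .
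\end{equation}
Similarly $m_R^0u$ and $m_R^0v$, restricted to one slab of $V$, satisfy these bounds.

\medskip\noindent\emph{(d) Estimates for one layer.} We claim that
\begin{equation}\label{one}
\|\cK_R\|\ls n_0^{1/2}\quad\text{if }\kappa\sim1,\qquad\|\cK_R\|\ls\Theta^Cn_0^{1/2-\delta}\quad\text{in all cases}.
\end{equation}
Normalize $\sum\|f_a\|_2^2=\sum\|h_b\|_2^2=1$.

Consider first $m_R^1$. Cut the packet $m_R^1u$ along the slabs of $V$ and $v$, and apply Lemma \ref{L1} to each piece. If $\kappa\sim1$, the constant in that lemma is $O(1)$, and \eqref{pack} with the Schwarz inequality gives the first bound. For the second bound, cut $m_R^1u$ along the slabs of $v$ and by the $\chi_I$. For each slab of $v$, apply \eqref{R1} with $n=n_0$. This gives $\Theta^C\log^{1/2}(2n_0)$. The term $m_R^2$ is symmetric.

Consider now $m_R^0$, and let $m_{ab}=1_{S_a\cap S_b'}m_R^0$. We write
\[
m_{ab}V=w_{ab}+e_{ab},\qquad w_{ab}=P(m_{ab}V).
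\]
The vector $(m_{ab})$ is bounded in $\ell^2$, and is Lipschitz in $\ell^2$ with constant $O(1/R)$. Since $e_{ab}=[m_{ab},P]V$, the function $e=(\sum|e_{ab}|^2)^{1/2}$ satisfies
\[
\|e(t)\|_r\ls\la\mu R\ra^{-1}\|V(t)\|_r .
\]
It vanishes outside a set of times of measure $O(n_0R)$. Hence $\|e\|_{L^2L^3}\ls n_0^{1/2}$ and $\|e\|_{L^4L^2}\ls(n_0/\mu)^{1/4}$. By \eqref{str}, the contribution of the $e_{ab}$ obeys both bounds in \eqref{one}.

The same commutator estimate, applied to $\omega$ smoothly truncated to $|\eta|\sim\mu$, gives
\[
\sum_{a,b}[\chi_Iw_{ab}]_R^2\ls1\qquad\text{for each }I .
\]
Only $O(n_0)$ intervals $I$ occur, so that Lemma \ref{L1} gives the first bound in \eqref{one}.

For the second bound, call $I$ \emph{heavy for} $a$ if $\|\cT(w,u_a)\|_2>\eps\|f_a\|_2[w]_R$ for some wave packet $w$ supported in $I$. Define heavy intervals for $b$ in the same way. Suppose that $p$ intervals are heavy for $a$. For each of them choose a packet and a free factor $v$ which show this, with phases such that the contributions add. Applying \eqref{R1} to the output paired with $f_a$, we get
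\[
p\,\eps\ls(\Theta\,p\log2p)^{1/2},\qquad\text{so that }p\ls(\Theta/\eps)^4 .
\]
By \eqref{R2}, the terms $(I,a,b)$ in which $I$ is not heavy for $a$, or not heavy for $b$, contribute $O(\Theta\eps^{1/3}n_0^{1/2})$. By Lemma \ref{L1} the remaining terms contribute at most
\[
C\Theta\sum_I\Big(\sum_{a:\,I\text{ heavy}}\|f_a\|_2^2\Big)^{1/2}\Big(\sum_{b:\,I\text{ heavy}}\|h_b\|_2^2\Big)^{1/2}\ls\Theta(\Theta/\eps)^4 .
\]
The choice $\eps=n_0^{-1/10}$ completes the proof of \eqref{one}.

\medskip\noindent\emph{(e) The sum over the layers.} We claim that, if $\|\cK_R\|\le B$ for all $R$, then
\begin{equation}\label{cotlar}
\Big\|\sum_R\cK_R\Big\|\ls B\log(2+n\Theta/B).
\end{equation}
The claim remains true if all the forms are restricted to a fixed set of cells. By the Cotlar--Stein lemma \cite[Ch.~VII]{St}, it suffices to prove that
\begin{equation}\label{orth}
\|\cK_R\cK_{R'}^*\|+\|\cK_R^*\cK_{R'}\|\ls(n\Theta)^C(R/R')^{1/18}\qquad\text{for }R'\ge8R .
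\end{equation}

Fix $j\in\{1,2\}$ and let $j'=3-j$. Let $m$ be the product of some $m_R^i$ with the indicator of a cell, and let $V$ now denote the free wave on that cell. We define two operators:
\begin{itemize}
\item $K_mf=\cT(V,mU\Pi_jf)$ for $f\in L^2$, with output in position $j'$;
\item $A_mw=\cT(V,w)$, with output in position $j$, on the Hilbert space of Schr\"odinger packets supported in $\operatorname{supp}m$, with the norm $[\cdot]_R$.
\end{itemize}
An output in position $j$ is taken with $\Pi=\Pi_j$. Both operators have norm $O(\Theta^C)$. Because of the factor $n^C$ in \eqref{orth}, we need only estimate $K_mK_{m'}^*$, where $m'$ is a similar function of scale $R'$.

We first show that
\begin{equation}\label{KA}
\|K_mf\|_2\ls\Theta^C\|f\|_2^{2/3}\|A_m^*f\|^{1/3}.
\end{equation}
If $i\ne j$, then $[mU\Pi_{j'}h]_R\ls\Theta\|h\|_2$ by \eqref{pack}. Hence $\|K_mf\|_2\ls\Theta\|A_m^*f\|$, which implies \eqref{KA}. If $i=j$, then $w=mU\Pi_jf$ satisfies $[w]_R\ls\Theta\|f\|_2$. Moreover, for any $h_I\in L^2$,
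\[
\Big[m\sum_I\chi_IU\Pi_{j'}h_I\Big]_R^2\ls\sum_I\|h_I\|_2^2 .
\]
By duality, $\sum_I\|\cT(V,\chi_Iw)\|_2^2\ls\|A_m^*f\|^2$, and \eqref{KA} follows from \eqref{R2}. Two applications of \eqref{KA} give
\[
\|K_mK_{m'}^*\|\ls\Theta^C\|K_{m'}A_m\|^{1/3}\ls\Theta^C\|A_{m'}^*A_m\|^{1/9}.
\]

It remains to estimate $\la A_mw,A_{m'}w'\ra$ when $[w]_R=[w']_{R'}=1$. We have $\|Vw\|_{L^2L^1}\le R^{1/2}$, and we need a bound for $F=U(t)\Pi_jA_{m'}w'$ on $\operatorname{supp}m$. Since $d$ is 1-Lipschitz, the supports of $m$ and $m'$ are at distance at least $R'/2$. Decompose $w'=\sum\chi_{I'}w'$ at scale $R'$, and let $(t,x)\in\operatorname{supp}m$.

If $\operatorname{dist}(t,I')\le R'/100$, the support of $\chi_{I'}w'$ is far from $x$ in space, in the region where the kernel of $U\Pi_j^2$ is $O(\Theta^CR'^{-2})$ by non stationary phase. The other intervals are grouped according to their dyadic distance from $t$ and estimated by Lemma \ref{L2}. Thus
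\[
|F(t,x)|\ls\Theta^C\sum_{\nu\ge0}\frac1{2^\nu R'}\Big(\sum_{\operatorname{dist}(t,I')\le2^\nu R'}[\chi_{I'}w']_{R'}^2\Big)^{1/2}.
\]
The right hand side has norm $O(\Theta^CR'^{-1/2})$ in $L^2_t$. Therefore $\|A_{m'}^*A_m\|\ls\Theta^C(R/R')^{1/2}$, which proves \eqref{orth}.

Now \eqref{low1}, \eqref{one} and \eqref{cotlar} give \eqref{S1}. They also give \eqref{S0} when $\kappa\sim1$.

\medskip\noindent\emph{(f) Proof of \eqref{S2}.} Summing over the steps of the wave factor, we may assume that it equals $1_JV$, with $V$ free. Call a slab of $u$ or $v$ \emph{bad} if there exist $R\ge1$, an interval $I$ of scale $R$ and two Schr\"odinger factors $w,y$ with the following properties:
\begin{itemize}
\item $w$ is a packet with $[w]_R\le1$, supported in the part of the slab where $t\in I\cap J$ and $d\ge R$;
\item $y$ is free, of norm at most 1, with no restriction on its spectrum;
\item $|\Lambda(V,w,y)|>\eps$ or $|\Lambda(V,y,w)|>\eps$.
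\end{itemize}
We first show that there are $O((\Theta/\eps)^C)$ bad slabs.

Take $p$ bad slabs of the same factor, with data $R_k,I_k,w_k,y_k$. Let $F_k$ be $\int W(-t)P(\bar w_ky_k)\,dt$ or $\int W(-t)P(\bar y_kw_k)\,dt$, as the case may be. After adjusting the phases we have $p\,\eps\le\|\sum F_k\|_2$, and $\|F_k\|_2\ls\Theta$ by Lemma \ref{L1}. Let $j\ne k$ and $R_j\le R_k$. Let $d_{jk}\ge R_k$ be the distance between the supports of $w_j$ and $w_k$, measured by the clock of these slabs. We claim that
\begin{equation}\label{gram}
|W(t)PF_k(x)|\ls\Theta^C/d_{jk}\qquad\text{for }(t,x)\in\operatorname{supp}w_j .
\end{equation}
Put $D=\operatorname{dist}(t,I_k)$. If the clock is $t$, then $D\ge d_{jk}/2$ and $c\ge1/\Theta$, and Lemma \ref{L4} applies. If the clock is a space coordinate and $cD\ge d_{jk}/4$, Lemma \ref{L4} applies again. In the remaining case the support of $w_k$ is well outside the sound cone of $(t,x)$. The kernel of $WP^2$ is $O(d_{jk}^{-2})$ there, while $\|w_ky_k\|_1\le R_k$. This proves \eqref{gram}.

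It follows that $|\la F_j,F_k\ra|\ls\Theta^CR_j/d_{jk}$. For fixed $j$, the slabs with $R_k\ge R_j$ are disjoint and have width at least $R_j$. The $\nu$-th of them on either side therefore has $d_{jk}\ge\nu R_j$. Hence $\|\sum F_k\|_2^2\ls\Theta^Cp\log2p$, and $p\ls(\Theta/\eps)^C$.

Call a cell \emph{exceptional} if its slabs for $u$ and $v$ are both bad. Each such cell contributes $O(\Theta^C)$, by \eqref{S1} with a bounded number of steps. Their total contribution is $O((\Theta/\eps)^C)$.

We now restrict all the forms to the other cells $\Gamma$. Let $w$ be a Schr\"odinger packet supported in their union, in the region where $t\in I\cap J$ and $d\ge R$. We claim that
\begin{equation}\label{good}
\|\cT(V,w)\|_2\ls\eps[w]_R .
\end{equation}
Test the output against $y=U\Pi_ih$ with $\|h\|_2=1$. On the support of $1_\Gamma w$ we can replace $y$ by $\chi1_\Gamma\rho_{R/2}y$, where $\chi(t)$ equals 1 on $I$, is smooth at scale $R$ and is supported in an interval of length $R$. The profiles $h_\Gamma$ of these functions satisfy
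\[
\sum_\Gamma\|(R\partial_t)^jh_\Gamma(t)\|_2^2\ls1\qquad(j\le3).
\]
Hence $h_\Gamma=\sum_\nu e^{2\pi i\nu t/R}h_{\Gamma\nu}$ on $I$, with $\sum_\Gamma\|h_{\Gamma\nu}\|_2^2\ls\la\nu\ra^{-6}$. Move the exponentials onto $w$. Since one slab of $\Gamma$ is not bad, the pairing is bounded by
\[
C\eps\sum_{\Gamma,\nu}\la\nu\ra[1_\Gamma w]_R\|h_{\Gamma\nu}\|_2\ls\eps[w]_R ,
\]
which is \eqref{good}.

Cut the packets $m_R^0u$ and $m_R^1u$ along the slabs of $v$, and $m_R^2v$ along those of $u$. By \eqref{pack}, \eqref{good} and \eqref{R2}, the restricted operators satisfy $\|\cK_R\|\ls\Theta^C\eps^{1/3}$. Together with \eqref{cotlar} and \eqref{low2}, this proves \eqref{S2}.

Finally, let $V=W(t)g$ with $g\in\mathcal S$. Then $\|V(t)\|_\infty\to0$ as $t\to\infty$. Moreover, since $g=P^2g\in L^1$, Lemma \ref{L4} with $t_0=0$ shows that no slab is bad when $\inf J$ is large. This proves the last assertion.
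\end{proof}

\begin{proof}[Proof of Proposition \ref{T}]
Take $\eps$ in \eqref{S2} to be a small negative power of $n_1n_2$, and form a suitable geometric mean with \eqref{S1}. We obtain, for step functions and with a new $\delta$,
\begin{equation}\label{gain}
|\Lambda(V,u,v)|\ls\Theta^Cn^{1/2-\delta}.
\end{equation}
Suppose that $u$ and $v$ have no remainders, and expand $1_JV$, $u$ and $v$ by \eqref{levels}. Let $j$ be the sum of the three indices. By \eqref{S0} and \eqref{gain}, the corresponding term is bounded by a constant times
\[
\min\big(\kappa(j+\log\Theta),\ \Theta^C4^{-\delta j}\big).
\]
The sum over the three indices is $O(\kappa\log^4\Theta)$. Part (3) follows from the last assertion of Lemma \ref{LS} and dominated convergence in this sum.

It remains to treat remainders. Let, for instance, $\kappa_1=\kappa$ and $\kappa_2=1$. Summing \eqref{elem} and \eqref{elem2} in the same way, we get $\|1_JVu\|_2\ls\kappa^{1/2}\log^2\Theta$ when $u$ has no remainder. The same bound holds when $u$ is a remainder, since then $\|u\|_{L^2L^\infty}\ls\kappa^{3/2}\|u\|_2\ls\kappa^{1/2}$. This settles the case where $v$ is a remainder, for which $\|v\|_2\le1$.

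Finally, let $u$ be a remainder and let $V,v$ be step functions. By \eqref{elem2}, $|\Lambda|\ls\Theta^2(n_0n_2)^{2/5}$. We claim that also
\[
|\Lambda|\ls\kappa\,(n_0n_2\log\Theta)^{1/2}.
\]
For $\kappa\sim1$ this follows from \eqref{elem}. For small $\kappa$ we use \eqref{nonres}. We have $\|u^{hi}\|_2\ls1$, and $u^{lo}=\int_{|\tau|\le1}e^{it\tau}U(t)f_\tau\,d\tau$ with
\[
\int\|f_\tau\|_2\,d\tau\ls\Big(\int_{|\tau|\le1}\frac{d\tau}{\kappa^2+|\tau|}\Big)^{1/2}\ls\log^{1/2}\Theta .
\]
The claim follows as in (b). Summation over \eqref{levels} then gives $O(\kappa\log^4\Theta)$, which completes the proof of (1) and (2).
\end{proof}

\section{The wave operators for (Z)$_3$}

We return to the original variables and carry out Step 2. The first lemma converts the time ordered Duhamel integral into one ordered by the clock. This type of representation goes back to \cite{IK,BIKT}. By a \emph{test function} for $X_\alpha$ we mean either a step function whose values satisfy $\sum\|h_b\|_2^2\le1$, or a remainder of norm at most 1. Test functions are bounded in $X_\alpha$. Those of the first kind are bounded in $L^\infty L^2$, and those of the second kind in $L^2L^2$.

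\begin{lemma}\label{LD}
Let $F\in L^\infty L^2$ have bounded time support. Then
\[
\Big\|P_\alpha\int_{-\infty}^tU(t-t')F(t')\,dt'\Big\|_{X_\alpha}\ls\sup_v\Big|\iint F\bar v\,dx\,dt\Big| ,
\]
where $v$ runs over the test functions. The analogous estimate holds for $W$ and $Y_\mu$, with step functions only.
\end{lemma}

\begin{proof}
When the clock is $t$, this is the duality in the definition of the 2-variation. Let $\alpha=(\lambda,e)$. The set of test functions is translation invariant, so that we may replace $F$ by $\Pi_\alpha F$. Let $k(t,x)$ be the kernel of $U(t)P_\alpha$, and write
\[
1_{t>0}\,k=1_{x\cdot e>0}\,k+E .
\]
The space time convolution of the first term with $F$ equals $[U(t)f(x\cdot e)](x)$, where
\[
f(a)=\int U(-t')P_\alpha\big(1_{x\cdot e<a}F(t')\big)\,dt' .
\]
The $V^2$ norm of $f$ is estimated by testing $F$ against step functions.

The kernel $E$ is supported where $t\,(x\cdot e)\le0$. In that region $|x-t\xi|\gtrsim|x|+\lambda|t|$ for $\xi\in\Xi_\alpha$. Non stationary phase gives, for $t\ne0$,
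\[
|E|+\lambda^{-2}|\partial_tE|\ls\lambda^3(1+\lambda|x|+\lambda^2|t|)^{-5},
\]
and the jump of $E$ at $t=0$ is bounded in $L^1_x$. The space time Fourier transform of $E$ is therefore $O((\lambda^2+|\tau|)^{-1})$. Hence $E*F$ is a remainder, and its norm is estimated by testing $F$ against remainders.
\end{proof}

Let $(\dot P_\mu)$ be a homogeneous Littlewood--Paley decomposition. Let $\cX^{s,\ell}$ be the Banach space of functions $z=(u,N)$ such that $S(-t)z(t)$ is continuous from $[-\infty,\infty]$ to $\cH^{s,\ell}$ and such that
\[
\|z\|^2=\sum_\alpha\lambda_\alpha^{2s}\big(\|P_\alpha u\|_{X_\alpha}^2+\|P_\alpha u\|_{L^\infty L^2}^2\big)+\sum_\mu q_\ell(\mu)^2\|\dot P_\mu N\|_{Y_\mu}^2<\infty .
\]
This space contains the free solutions with data in $\cH^{s,\ell}$. For an interval $J$ and $t_0\in\bar J$ we set
\[
\cB_J(z,z')(t)=-i\int_{t_0}^t1_J(t')\,S(t-t')\big((\operatorname{Re}N)u',\ \omega(u\bar u')\big)(t')\,dt' .
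\]
The products are defined by inserting the frequency decompositions and summing over the compatible triples.

\begin{proposition}\label{PB}
Assume \eqref{range}.

(1) The map $\cB_J$ is bounded on $\cX^{s,\ell}\times\cX^{s,\ell}$ with values in $\cX^{s,\ell}$, uniformly in $J$ and $t_0$. This includes $J=[T,\infty)$ and $t_0=\infty$.

(2) If $z_0$ is a free solution in $\cX^{s,\ell}$, the operator norms of $\cB_J(z_0,\cdot)$ and $\cB_J(\cdot,z_0)$ tend to zero as $|J|\to0$, and also as $\inf J\to\infty$.
\end{proposition}

\begin{proof}
Let first $J$ be bounded. We combine Lemma \ref{LD} with Proposition \ref{T}. The $L^\infty L^2$ norms are obtained by testing against free solutions on subintervals of $J$, and a change of $t_0$ adds a free solution controlled by them. The term containing $\bar N$ gives the conjugate of $\Lambda$, with the two Schr\"odinger factors exchanged.

We include the weights of $\cX^{s,\ell}$, and use $\lambda\ge1/\kappa$ and \eqref{range}. The contribution of a triple with $\mu\ge1$ then has norm at most $C\log^4\Theta$ times the following quantity:
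\[
\begin{array}{ll}
\text{output }u,\ \kappa\sim1: & \lambda^{-1/2}\mu^{-\ell}\le(\mu/\lambda)^{1/2},\\[2pt]
\text{output }u\text{ of high frequency},\ \kappa\ll1: & \lambda^{-1/2-\ell}\kappa^{1/2-s}\le\kappa^{\ell+1-s},\\[2pt]
\text{output }u\text{ of low frequency},\ \kappa\ll1: & \lambda^{-1/2-\ell}\kappa^{1/2+s}\le\kappa^{1/2},\\[2pt]
\text{output }N,\ \kappa\sim1: & \mu^{\ell+1}\lambda^{-1/2-2s}\le(\mu/\lambda)^{\ell+1},\\[2pt]
\text{output }N,\ \kappa\ll1: & \lambda^{\ell+1/2-2s}\kappa^{1/2-s}\le\kappa^{s-\ell}.
\end{array}
\]
For $\mu<1$ we have $\kappa\sim1$. The corresponding quantities are $\lambda^{-1/2}\log^{-5}(2/\mu)$ for the output $u$, and at most $\mu\lambda^{-1/2}\log^5(2/\mu)$ for the output $N$. In every case the norm of the contribution is $O(1/\log\Theta)$.

Recall that two frequencies of the triple are of order $\lambda$ and the third is of order $\lambda/\Theta$. For nonnegative sequences indexed by dyadic numbers,
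\[
\sum_\lambda\sum_{\Theta\ge\Theta_0}\frac{a_\lambda\,a'_\lambda\,a''_{\lambda/\Theta}}{\log\Theta}\ls(\log\Theta_0)^{-1/2}\|a\|_{\ell^2}\|a'\|_{\ell^2}\|a''\|_{\ell^2}.
\]
This proves (1) for bounded $J$. It also shows that the triples with large $\Theta$ contribute little.

To prove (2) for bounded $J$, we may therefore assume that the data of $z_0$ have Fourier transforms in $C_c^\infty(\R^3\setminus0)$, and consider a single triple. If $|J|\to0$, the source term tends to zero in $L^1L^2\cap L^2L^2$, which suffices by Lemma \ref{LD}. The same is true as $\inf J\to\infty$ when the fixed factor is the Schr\"odinger one, since it decays like $t^{-3/2}$ in $L^\infty$. When the fixed factor is the wave one, it tends to zero in $L^2(J,L^\infty)$. This disposes of the terms in which the input or the test function is a remainder. The other term tends to zero by Proposition \ref{T}(3).

It remains to pass to $J=[T,\infty)$. For this we check that $\cB_{J'}(z,z')\to0$ in $\cX^{s,\ell}$ when $J'$ is bounded and $\inf J'\to\infty$. By dominated convergence we may again consider one triple. A function in $V^2$ has a limit at infinity, and its 2-variation on $[t,\infty)$ tends to zero as $t\to\infty$. This gives the result for the output $N$, whose 2-variation is bounded uniformly in $J$. For the output $u$, we write the wave input as a free solution plus a term whose restriction to $J'$ tends to zero in $Y_\mu$, and we use (2) and (1). Thus $\cB_{[T,\infty)}$ exists as a strong limit and inherits both statements.
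\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Write $\cX=\cX^{0,-1/2}$. Fix $\varphi_0\in\cH$ and let $z_0=S(t)\varphi_0$. We consider the equation
\begin{equation}\label{fix}
z=S(t)\varphi+\cB_J(z,z).
\end{equation}
By Proposition \ref{PB}, there are $\rho>0$ and a neighbourhood $\mathcal O$ of $\varphi_0$ with the following property. If $|J|$ is small enough or $\inf J$ is large enough, then for all $\varphi\in\mathcal O$ and $t_0\in\bar J$ the right hand side of \eqref{fix} is a contraction of the ball $\|z-z_0\|\le\rho$ into the ball of radius $\rho/2$. If $\varphi_0=0$, this holds for every $J$. The fixed point is a real analytic function of $\varphi$.

We first identify these fixed points with the solutions defined in the introduction. The equation commutes with space translations. If all derivatives of $\varphi$ lie in $\cH$, the translates of $\varphi$ form a smooth family in $\cH$, so that those of $z$ form a smooth family in $\cX$. Hence $z$ is a smooth solution on $J$. By density, every fixed point is a solution on $J$.

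Conversely, take a smooth solution and a short interval $J\ni t_0$, and continue the solution freely outside $J$. By Lemma \ref{LD}, the resulting function lies in $\cX$, and its distance to the free solution with the same value at $t_0$ tends to zero with $|J|$. It is therefore the fixed point. Thus smooth solutions are determined by their value at one time. By the continuity of the fixed point in $\varphi$, any solution agrees near each $t_0$ with the fixed point having the same value at $t_0$. Hence every solution is determined by its value at one time.

Now take $\varphi_0=z_+$ and $J=[T,\infty)$ with $T$ large. The fixed point with $t_0=\infty$ and $\varphi=z_+$ satisfies \eqref{conv}. Let $z'$ be another solution satisfying \eqref{conv}, and choose $t_1\ge T$ such that $\varphi_1=S(-t_1)z'(t_1)\in\mathcal O$. The fixed point with $t_0=t_1$ and $\varphi=\varphi_1$ agrees with $z'$ for $t\ge t_1$. Its profile therefore tends to $z_+$, so that it solves \eqref{fix} with $t_0=\infty$ and $\varphi=z_+$. Since it lies in the ball, it equals $z$. This proves (1).

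For $T$ large we also have $S(-T)z(T)\in\mathcal O$, by Proposition \ref{PB}(2). Consider the maps
\[
\varphi\mapsto S(-T)z(T)\quad(t_0=\infty),\qquad\varphi\mapsto\lim_{t\to\infty}S(-t)z(t)\quad(t_0=T),
\]
where $z$ is the corresponding fixed point. They are analytic on $\mathcal O$. By uniqueness in the ball, they are inverse to each other near $z_+$ and its image. With $\varphi_0=0$, the same argument applies for $T=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Under \eqref{range} the same contraction works in $\cX^{s,\ell}$, possibly with a larger $T$. By uniqueness it gives the same solution.

Let now $s=\ell+1>1/2$. We solve in $\cX^{s-\eps,\ell}$ with $\eps>0$ small, and we estimate the Schr\"odinger component of $\cB_J(z,z)$ in $L^\infty H^s$. This costs at most a factor $\lambda^\eps$ in the bounds for the output $u$ in the proof of Proposition \ref{PB}. When $\kappa\sim1$, or when the output has low frequency, that factor is absorbed because $\ell>-1/2$. In the remaining case the test function is free and has frequency $\lambda$, so that Proposition \ref{T}(2) applies.In all three cases the contribution of a triple is $O(\lambda^{-\delta'})$ for some $\delta'>0$, after summation over $\mu$. The series therefore converges in $L^\infty H^s$. Each of its terms has a continuous profile which vanishes at infinity, and the result follows.
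\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
The quadratic term is $\cB_{[0,\infty)}(z_0,z_0)(0)$, with $z_0=S(t)z_+$ and $t_0=\infty$. For the data considered, the time integral converges absolutely at both ends. Replace $z_+$ by $S(-a)z_+$ and let $a\to\infty$. The integral over the whole line then satisfies the same bound. For free factors $V,u,v$ this gives
\begin{gather*}
|\Lambda(V,u,v)+\overline{\Lambda(V,v,u)}|\ls\|q_\ell(\omega)V\|_2\,\|u\|_{H^s}\|v\|_{H^{-s}},\\
|\Lambda(\omega V,u,u)|\ls\|q_\ell(\omega)^{-1}V\|_2\,\|u\|_{H^s}^2 ,
\end{gather*}
where the norms are those of the data. Let all the data have Fourier transform $\lambda^{-3/2}\psi(|\xi|/\lambda)$, with $\psi\ge0$ as in Section 2 and $\lambda$ large. Then
\[
\Lambda(V,u,v)=C\iint\delta\big(\tfrac12|\xi'|^2-\tfrac12|\xi|^2-|\xi'-\xi|\big)\,\hat V(\xi'-\xi)\,\hat u(\xi)\,\hat v(\xi')\,d\xi\,d\xi'\sim\lambda^{-1/2},
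\]
and similarly $\Lambda(\omega V,u,u)\sim\lambda^{1/2}$. Hence $\lambda^{-1/2}\ls\lambda^\ell$ and $\lambda^{1/2}\ls\lambda^{2s-\ell}$, which proves the result.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGHN} I. Bejenaru, Z. Guo, S. Herr, K. Nakanishi, Well-posedness and scattering for the Zakharov system in four dimensions, Anal. PDE 8 (2015), 2029--2055.
\bibitem{BH} I. Bejenaru, S. Herr, Convolutions of singular measures and applications to the Zakharov system, J. Funct. Anal. 261 (2011), 478--506.
\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces, Ann. of Math. 173 (2011), 1443--1506.
\bibitem{CHN} T. Candy, S. Herr, K. Nakanishi, The Zakharov system in dimension $d\ge4$, J. Eur. Math. Soc. 25 (2023), 3177--3228.
\bibitem{CN} T. Candy, K. Nakanishi, Scattering for the 4D Zakharov system below the ground state, arXiv:2606.19634.
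\bibitem{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997), 384--436.
\bibitem{GV} J. Ginibre, G. Velo, Scattering theory for the Zakharov system, Hokkaido Math. J. 35 (2006), 865--892.
\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi, C. Wang, Generalized Strichartz estimates and scattering for 3D Zakharov system, Comm. Math. Phys. 331 (2014), 239--259.
\bibitem{GN} Z. Guo, K. Nakanishi, Small energy scattering for the Zakharov system with radial symmetry, Int. Math. Res. Not. (2014), 2327--2342.
\bibitem{GNW} Z. Guo, K. Nakanishi, S. Wang, Global dynamics below the ground state energy for the Zakharov system in the 3D radial case, Adv. Math. 238 (2013), 412--441.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.
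\bibitem{HPS} Z. Hani, F. Pusateri, J. Shatah, Scattering for the Zakharov system in 3 dimensions, Comm. Math. Phys. 322 (2013), 731--753.
\bibitem{IK} A. Ionescu, C. Kenig, Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\ge3$, Comm. Math. Phys. 271 (2007), 523--559.
\bibitem{KTs} I. Kato, K. Tsugawa, Scattering and well-posedness for the Zakharov system at a critical space in four and more spatial dimensions, arXiv:1512.00551.
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.
\bibitem{KoT} H. Koch, D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005), 217--284.
\bibitem{Kra} I. Krasikov, Approximations for the Bessel and Airy functions with an explicit error term, LMS J. Comput. Math. 17 (2014), 209--225; arXiv:1107.2007.
\bibitem{OT} T. Ozawa, Y. Tsutsumi, Global existence and asymptotic behavior of solutions for the Zakharov equations in three space dimensions, Adv. Math. Sci. Appl. 3 (1993/94), 301--334.
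\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.
\bibitem{San} A. Sanwal, Local well-posedness for the Zakharov system in dimension $d\le3$, arXiv:2103.09259.
\bibitem{Shi} A. Shimomura, Scattering theory for Zakharov equations in three-dimensional space with large data, Commun. Contemp. Math. 6 (2004), 881--899.
\bibitem{Spi} M. Spitz, Randomized final-state problem for the Zakharov system in dimension three, arXiv:2012.13297.
\bibitem{St} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.
\bibitem{Zak} V. E. Zakharov, Collapse of Langmuir waves, Sov. Phys. JETP 35 (1972), 908--914.
\end{thebibliography}

\end{document}
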